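\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\bt}{\mathbf t}
\newcommand{\q}{\mathbf q}
\newcommand{\x}{\mathbf x}
\newcommand{\1}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sect}[1]{\par\bigskip{\large\bf #1}\par\nopagebreak\medskip}
\newcommand{\no}[1]{\par\medskip{\bf #1}}

\begin{document}

\title{Givental's formula and rational tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Givental's formula for the total descendent
potential of a toric Fano manifold, and of the resulting Virasoro
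constraints. The proof applies whenever quantum cohomology is semisimple.
Fixed point localization and mirror integrals, used by Givental, and the
stable cohomology of mapping class groups, used by Teleman, are replaced by
one observation about powers of a curve. Once the one-point classes have been
matched, the leading term of any discrepancy in the formula would define a
non-zero derivation of the quantum cohomology algebra, and a semisimple
algebra has none.
\end{abstract}

\maketitle

\sect{1. Gromov -- Witten classes.}

Fix a complex projective manifold $X$ of dimension $D$ without odd
cohomology. Write $H=H^*(X;\CC)$ and $N=\dim H$. Let $(\cdot,\cdot)$ be the
Poincar\'e pairing, and let $\phi_\alpha\in H^{2d_\alpha}(X)$ and
$\phi^\alpha$ be dual bases. The grading operator $\mu=-\mu^*$ is given by
$\mu\phi_\alpha=(d_\alpha-D/2)\phi_\alpha$, and $\rho$ denotes the cup-product
with $c_1(X)$. We write $\p_a$ for the derivative in
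$t=\sum t^\alpha\phi_\alpha$ along $a\in H$. The Euler field is
$E=c_1(X)+\sum(1-d_\alpha)t^\alpha\phi_\alpha$.

Let $X_{g,n,d}$ be the spaces of stable maps, with degrees $d$ taken modulo
torsion, and let $\Lambda$ be the Novikov ring. The object to be computed is
the {\em total descendent potential}, a function of $\bt(z)=\sum t_kz^k$:
\[ \D_X=\exp\sum_{g,n,d}\frac{\hbar^{g-1}Q^d}{n!}\int_{[X_{g,n,d}]}
\prod_{j=1}^n\Big(\sum_k\psi_j^k\ev_j^*t_k\Big). \]
For $X=point$ it is the Witten -- Kontsevich function $\tau$.

We shall work with cohomology classes rather than with their integrals. For
$2g-2+n>0$ let $\ct:X_{g,n+l,d}\to\M_{g,n}$ forget the map and the last $l$
points. The {\em Gromov -- Witten classes} are
\[ \Omega_{g,n}(a_1,\dots,a_n)=\sum_{l,d}\frac{Q^d}{l!}\,\ct_*\Big(
[X_{g,n+l,d}]\cap\prod_{j\le n}\ev_j^*a_j\prod_{j>n}\ev_j^*t\Big). \]
They lie in $H^{even}(\M_{g,n};\Lambda[[t]])$. The quantum product, defined by
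$(a\bullet b,c)=\Omega_{0,3}(a,b,c)$, is commutative and associative with unit
$\1$.

\no{1.1.} {\em The axioms} \cite{KM1,Be}. Let $\pi:\M_{g,n+1}\to\M_{g,n}$
forget the last point, and let $\deg$ act on $H^j(\M_{g,n})$ as multiplication
by $j/2$. Restriction to a boundary divisor will always mean pull-back by the
gluing map.

\smallskip\noindent
(A) The restriction of $\Omega$ to a boundary divisor is given by the classes
$\Omega$ of the normalized curve, with $\sum\phi_\alpha\otimes\phi^\alpha$
inserted at the two branches of the node.

\smallskip\noindent
(B) $\pi_*\Omega_{g,n+1}(a_1,\dots,a_n,a)=\p_a\Omega_{g,n}(a_1,\dots,a_n)$.

\smallskip\noindent
(C) $\pi_*\big(\psi_{n+1}\Omega_{g,n+1}(a_1,\dots,a_n,\1)\big)
=(2g-2+n)\,\Omega_{g,n}(a_1,\dots,a_n)$.

\smallskip\noindent
(D) $\big(\deg+E-(2g-2+n)\frac D2\big)\,\Omega_{g,n}(a_1,\dots,a_n)
=\sum_j\Omega_{g,n}(a_1,\dots,\mu a_j,\dots,a_n)$.

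\no{1.2.} {\em Coefficients.} Functions of $t$ will be replaced by their
Taylor series at a point $t_*$ where $\bullet$ is semisimple. They then belong
to $\cO=\KK[[t-t_*]]$ for an algebraically closed field $\KK\supset\CC$. We
need two cases.

(i) The point $t_*$ is generic. Here $\KK$ is the algebraic closure of the
fraction field of $\Lambda[[t]]$, and Taylor expansion embeds $\Lambda[[t]]$
in $\cO$.

(ii) The manifold $X$ is Fano and $t_*\in H^2(X;\CC)$. By the divisor equation
and the dimension formula, the Taylor coefficients of $\Omega_{g,n}$ at $t_*$
are finite sums of multiples of $Q^de^{\langle t_*,d\rangle}$. One may keep $Q$
as variables or put $Q=1$.

\no{1.3.} {\em Remark.} Our goal is the pair of statements 7.2 and 7.3, which
are Theorem 10.5 and Corollary 10.6 of Givental's paper \cite{G}. The new part
of the proof occupies sections 2 and 4. Sections 3, 5 and 6 contain the formal
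properties of Givental's formula. These are known, and we include the
computations so that the whole argument can be checked. Earlier proofs are
discussed in 7.4.

\sect{2. Rational tails.}

Fix $g\ge1$ and put $Y_n=\M_{g,n+1}$, with marked points numbered $0,\dots,n$.
For $I\subset\{0,\dots,n\}$ with $|I|\ge2$, the {\em tail divisor}
\[ Z_I\cong Y_{n+1-|I|}\times\M_{0,|I|+1} \]
parametrizes curves on which the points of $I$ lie on a rational tail. In the
first factor the node takes the place of the least element of $I$. The other
boundary divisors of $Y_n$ will be called {\em essential}. They are glued from
curves of genus less than $g$.

\no{2.1. Theorem.} {\em Let $A$ be a commutative unital $\cO$-algebra spanned
by idempotents. Fix $k$, and let $\Xi_n(a_0,\dots,a_n)\in H^k(Y_n;\cO)$,
$n\ge0$, be $\cO$-multilinear functions of $a_j\in A$ such that:

(i) $\Xi_n$ restricts to zero on the essential divisors;

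(ii) $\Xi_n(a_0,\dots,a_n)$ restricts on $Z_I$ to $\Xi_{n+1-|I|}\otimes1$,
with the argument $\prod_{i\in I}a_i$ at the node and $a_j$ at each point
$j\notin I$;

(iii) $\Xi_0=0$.

\noindent Then $\Xi_n=0$ for all $n$.}

\no{2.2.} {\em Pure classes.} For a smooth quasi-projective variety $Y$, call
a class {\em pure} if it belongs to the lowest weight part
$\bigoplus_jW_jH^j(Y)$ of the cohomology. We use the following standard facts
(\cite{De}, II, 3.2.17 and III, 8.2.8).

(a) If $Y$ is compact, all classes are pure. Pull-backs and proper
push-forwards preserve purity.

(b) A pure class on a Zariski open subset of $Y$ extends to a pure class on
$Y$.

(c) If $Y$ is compact, a class which vanishes on the complement of a normal
crossing divisor is a sum of push-forwards from the normalizations of its
components.

With coefficients in characteristic zero these facts hold equally for the
orbifolds considered below; compare \cite{AC}.

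\no{2.3.} {\em Proof of the theorem.} Let $\cC\to\cM_{g,1}$ be the universal
smooth curve, with its section $x_0$, and let $\cC^n=\{(x_1,\dots,x_n)\}$ be
its $n$-th fibre power. For $0\le i<j\le n$ let $\iota_{ij}:\cC^{n-1}\to\cC^n$
insert $x_j=x_i$, and let $p_j:\cC^n\to\cC^{n-1}$ omit $x_j$. The complement of
the diagonals $x_i=x_j$ in $\cC^n$ is $\cM_{g,n+1}$.

\smallskip
{\em Step 1: passing to $\cC^n$.} Let $Y_n^\circ\subset Y_n$ be the complement
of the essential divisors. By (i) and 2.2(c),
\begin{equation}\label{orth}
\int_{Y_n}\Xi_n\,\gamma=0\quad\text{whenever }\gamma|_{Y_n^\circ}=0 .
\end{equation}
Contraction of rational tails gives a map $\sigma:Y_n^\circ\to\cC^n$. For a
pure class $\alpha$ on $\cC^n$, extend $\sigma^*\alpha$ to a class
$\bar\alpha$ on $Y_n$ and put
\[ \lambda_n(a_0,\dots,a_n;\alpha)=\int_{Y_n}\Xi_n(a_0,\dots,a_n)\,\bar\alpha .\]
By \eqref{orth} the choice of the extension does not matter. We claim that for
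pure $\alpha$ on $\cC^{n-1}$
\begin{equation}\label{diag}
\lambda_n(a_0,\dots,a_n;\iota_{ij*}\alpha)=
\lambda_{n-1}(a_0,\dots,a_ia_j,\dots,\widehat{a_j},\dots,a_n;\alpha).
\end{equation}
Indeed, $\iota_{ij*}\alpha$ is the product of $p_j^*\alpha$ with the class of
the diagonal. Its pull-back by $\sigma$ therefore extends to
$\sum_{I\ni i,j}[Z_I]\,\pi_j^*\bar\alpha$, where $\pi_j:Y_n\to Y_{n-1}$ forgets
the point $j$. By (ii), the term $I=\{i,j\}$ gives the right side of
\eqref{diag}. If $|I|\ge3$, the second factor of $Z_I$ has positive dimension
and is contracted by $\sigma$. Hence the integral of $\pi_j^*\bar\alpha|_{Z_I}$
along this factor vanishes on $Y^\circ_{n+1-|I|}$, and the term contributes
nothing by (ii) and \eqref{orth}.

\smallskip
{\em Step 2: many points.} The operators $\varepsilon_j=\iota_{0j*}p_{j*}$ are
commuting projectors on $H^*(\cC^n)$ which preserve degree and purity. Call a
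pure class {\em reduced} if it is killed by all $p_{j*}$, or equivalently if it
is fixed by the projector $\Pi=\prod_{j=1}^n(1-\varepsilon_j)$.

This projector acts on the Leray spectral sequence of $\cC^n\to\cM_{g,1}$. On
the cohomology $H^*(\Sigma)^{\otimes n}$ of a fibre its image is
$(H^0(\Sigma)\oplus H^1(\Sigma))^{\otimes n}$, which lies in degrees $\le n$.
The base has real dimension $6g-4$, so reduced classes have degree at most
$6g-4+n$. On the other hand, $\lambda_n$ vanishes except on classes of degree
$6g-4+2n-k$. Thus {\em $\lambda_n$ vanishes on reduced classes when $n>k$.}

\smallskip
{\em Step 3: removing a point.} Suppose that $n\ge1$ and that $\lambda_{n+1}$
vanishes on reduced classes. Given a reduced class $\alpha$ on $\cC^n$, put
\[ \beta=(\iota_{n,n+1})_*\alpha-(\iota_{0,n})_*\alpha-(\iota_{0,n+1})_*\alpha
\ \in H^*(\cC^{n+1}). \]
The three maps replace the last coordinate $x$ by $(x,x)$, $(x_0,x)$ and
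$(x,x_0)$. Each of $p_{n*}$ and $p_{n+1*}$ sends $\beta$ to
$\alpha-\alpha-\varepsilon_n\alpha=0$, and $p_{j*}$ with $j<n$ kills all three
terms. So $\beta$ is reduced, and
$\lambda_{n+1}(a,a_1,\dots,a_{n-1},b,c;\beta)=0$. Write
$f(a,b)=\lambda_n(a,a_1,\dots,a_{n-1},b;\alpha)$. By \eqref{diag} the last
equation is the Leibniz rule
\[ f(a,bc)=f(ab,c)+f(ac,b). \]
For an idempotent $b=c=e$ it gives $f(a(1-2e),e)=0$ for all $a$. As
$(1-2e)^2=1$, we get $f(\cdot,e)=0$, and therefore $f=0$. By descending
induction from Step 2, {\em $\lambda_n$ vanishes on reduced classes for every
$n\ge1$.}

\smallskip
{\em Step 4: induction on $n$.} Let $n\ge1$ and assume that $\Xi_m=0$ for
$m<n$. By (i) and (ii), $\Xi_n$ restricts to zero on all boundary divisors.
Take any $\gamma\in H^*(Y_n)$ and extend $\gamma|_{\cM_{g,n+1}}$ to a pure
class $\alpha$ on $\cC^n$. Applying $\Pi$ changes $\alpha$ only by classes
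supported on the diagonals, so we may take $\alpha$ reduced. Since
$\gamma-\bar\alpha$ vanishes on $\cM_{g,n+1}$, 2.2(c) gives
\[ \int_{Y_n}\Xi_n\,\gamma=\int_{Y_n}\Xi_n\,\bar\alpha
=\lambda_n(\dots;\alpha)=0 .\]
By Poincar\'e duality, $\Xi_n=0$. \qed

\no{2.4.} {\em Remark.} The theorem was suggested by the contractibility of
the space of non-empty finite subsets of a connected curve (\cite{BD}, 3.4.1),
and by the appearance of K\"ahler differentials in higher Hochschild homology
\cite{Pi}. The alternating sums in Steps 2 and 3 are of the kind used by Gross
and Schoen \cite{GS} to define modified diagonals. Induction by restriction to
the boundary, supported by weights, is the method of Arbarello and Cornalba
\cite{AC}.

\sect{3. The sum over graphs.}

{\bf 3.1.} {\em The asymptotic solution.} We recall the genus $0$ data in
terms of which Givental's formula is stated. Let $e_1,\dots,e_N$ be the
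primitive idempotents of $(H\otimes\cO,\bullet)$. Write $a=\sum a^ie_i$ for
$a\in H$, and $\Delta_i^{-1}=(e_i,e_i)$. The coefficients of $E=\sum u^ie_i$
are the canonical coordinates, so that $\p_au^i=a^i$. Put
$U=\operatorname{diag}(u^i)$, and let $\Psi$ be the matrix whose columns are
the orthonormal vectors $\Delta_i^{1/2}e_i$. There is a unique series
$R(z)=1+R_1z+\cdots$ such that
\[ (z\p_a-a\bullet)\,\Psi R\,e^{U/z}=0,\qquad R^*(-z)R(z)=1,\qquad
(z\p_z+E)R=0 . \]
It is constructed by a recursion on the coefficients \cite{D,G2,G1}, which is
valid over $\cO$.

Let $m_i(z)$ be the $i$-th column of $\Psi R(-z)$. By (D) for $\Omega_{0,3}$,
the operator $E+\mu+D/2$ is a derivation of $\bullet$. It therefore kills each
$e_i$, and this gives $(E+\mu)\Psi=0$. The conditions on $R$ now read
\begin{equation}\label{m}
\begin{gathered}
z\p_am_i=(a^i-a\bullet)\,m_i,\qquad (m_i(z),m_j(-z))=\delta_{ij},\\
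(z\p_z+E+\mu)\,m_i=0 .
\end{gathered}
\end{equation}
Define power series $V_{ij}$, $y_i$ and classes $K_i$ by
\begin{gather*}
V_{ij}(z,w)=\frac{\delta_{ij}-(m_i(z),m_j(w))}{z+w},\\
y_i(z)=(\1,m_i(z))=\exp\sum_{k\ge0}b_{ik}z^k,\qquad
K_i=\exp\Big(-\sum_{k\ge0}b_{ik}\kappa_k\Big).
\end{gather*}
Here $\kappa_k=\pi_*\psi_{n+1}^{k+1}$ on $\M_{g,n}$. In particular
$\kappa_0=2g-2+n$, and $e^{-b_{i0}}$ stands for $\Delta_i^{1/2}$.

\no{3.2.} {\em Definition.} Let $\Gamma$ run over the stable graphs of genus
$g$ with $n$ legs whose vertices are coloured by $1,\dots,N$. Give a vertex of
colour $i$ the weight $K_i$. Give the $j$-th leg, if it is attached to a vertex
of colour $i$, the weight $(a_j,m_i(\psi_j))$. Give an edge with ends of
colours $i,j$ the weight $V_{ij}(\psi',\psi'')$, where $\psi',\psi''$ are the
cotangent classes at the node. With $\xi_\Gamma$ the gluing map, put
\[ G_{g,n}(a_1,\dots,a_n)=\sum_\Gamma\frac{1}{|\operatorname{Aut}\Gamma|}\,
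\xi_{\Gamma*}(\text{product of the weights}). \]
For $g\ge1$ let $G^i_{g,n}$ be the sum over those $\Gamma$ which have a vertex
of genus $g$ and colour $i$. For instance, $G^i_{g,1}(a)=K_i\,(a,m_i(\psi))$.

\no{3.3. Lemma.} {\em Let $y(z)=\exp\sum b_kz^k$ and
$K=\exp(-\sum b_k\kappa_k)$. For power series $h(z)=\sum h_kz^k$ and
$f=f(\psi_1,\dots,\psi_n)$ one has}
\[ \pi_*\big(K\,y(\psi_{n+1})h(\psi_{n+1})\,f\big)=
K\Big(f\sum_{k\ge0}h_{k+1}\kappa_k+
h_0\sum_{j=1}^n\frac{f-f|_{\psi_j=0}}{\psi_j}\Big). \]

{\em Proof.} Since $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$, we have
$K\,y(\psi_{n+1})=\pi^*K$. The first sum comes from
$\psi_{n+1}\psi_j=\psi_{n+1}\pi^*\psi_j$, and the second is the string
equation. \qed

\no{3.4. Proposition.} {\em The classes $G_{g,n}$ satisfy {\rm (A)--(D)}, and
$G_{0,3}=\Omega_{0,3}$. The classes $G^i_{g,n}$ satisfy {\rm (B)} and
{\rm (D)}, and restrict on tail divisors to
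$\sum_\alpha G^i_g(\dots\phi_\alpha\dots)\otimes G_0(\phi^\alpha,\dots)$.}

\medskip
{\em Proof.} First,
$G_{0,3}(a,b,c)=\sum\Delta_i^{-1}a^ib^ic^i=(a\bullet b,c)$.

\smallskip
(A) By the rule for intersecting boundary strata (\cite{GP}, Appendix A), the
restriction of $G$ to a boundary divisor is a sum over graphs with a
distinguished edge representing that divisor. This edge arises in two ways. It
may be an edge of $\Gamma$, and then it acquires the excess factor
$-\psi'-\psi''$. Or it may come from degenerating a vertex of $\Gamma$. In that
case its ends have the same colour $i$, and the weight $K_i$ is inherited by
the resulting vertices because $\kappa$-classes are additive. The total weight
of the distinguished edge is therefore
\[ \delta_{ij}-(\psi'+\psi'')V_{ij}(\psi',\psi'')=
\sum_\alpha(\phi_\alpha,m_i(\psi'))\,(\phi^\alpha,m_j(\psi'')), \]
which is the weight of two legs carrying $\sum\phi_\alpha\otimes\phi^\alpha$.

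\smallskip
(B) A graph with $n+1$ legs is obtained from its stabilization $\Gamma$ by
attaching the last leg either to a vertex of $\Gamma$, or to a new trivalent
vertex of genus $0$ placed on a leg or an edge of $\Gamma$. Summing over all
such places accounts for the automorphism factors. We show that the
push-forwards of these terms differentiate the weights of $\Gamma$ one at a
time.

{\em Vertices.} If the last leg is attached to a vertex of $\Gamma$ of colour
$i$, apply 3.3 with $y=y_i$ and
\begin{equation}\label{h}
h=(a,m_i)/y_i=a^i-z\,\p_a\ln y_i ,
\end{equation}
where the second equality follows from \eqref{m}. The first sum in 3.3 turns
$K_i$ into $\p_aK_i$. We assign the terms of the second sum to the adjacent
legs and edges.

{\em Legs.} A new vertex of colour $l$, together with the last leg, has weight
$\Delta_l^{1/2}(a,m_l(0))=a^l$. Also
$V_{il}(z,0)=(m_i(0)-m_i(z),m_l(0))/z$. So a leg of weight $(b,m_i(z))$
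receives
\[ a^i\,\frac{(b,m_i(z)-m_i(0))}{z}+\sum_lV_{il}(z,0)\,a^l\,(b,m_l(0))
=\frac{(b,(a^i-a\bullet)m_i(z))}{z}, \]
which equals $\p_a(b,m_i(z))$ by \eqref{m}.

{\em Edges.} In the same way an edge of weight $V=V_{ij}(z,w)$ receives
\[ a^i\,\frac{V-V|_{z=0}}{z}+a^j\,\frac{V-V|_{w=0}}{w}+
\frac{\big(a\bullet(m_i(0)-m_i(z)),\,m_j(0)-m_j(w)\big)}{zw}. \]
After multiplication by $zw$ the terms $(m_i(0),m_j(w))$ and $(m_i(z),m_j(0))$
cancel, and there remains
\[ (a\bullet m_i(z),m_j(w))+(a^iw+a^jz)V-a^i\delta_{ij}. \]
This agrees with the expression given by \eqref{m}:
\[ zw\,\p_aV=(a\bullet m_i(z),m_j(w))-\frac{a^iw+a^jz}{z+w}\,(m_i(z),m_j(w)). \]

(C) The factor $\psi_{n+1}$ kills the terms with a new vertex. By 3.3 with
$h=z$, each vertex of $\Gamma$ contributes the factor $\kappa_0$, and these
numbers add up to $2g-2+n$.

\smallskip
(D) Apply the derivation $\deg+E$ and use the last equation of \eqref{m}. On a
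leg it replaces $a$ by $\mu a$. It multiplies the weight of an edge by $-1$,
which offsets the codimension of the node. Finally $(z\p_z+E)\ln y_i=-D/2$, so
$K_i$ is multiplied by $\kappa_0D/2$.

\smallskip
Forgetting a leg, or degenerating a vertex along a tail divisor, does not
affect the presence of a vertex of genus $g$ and colour $i$. The same
computations thus prove the statements about $G^i$. \qed

\no{3.5.} {\em Remark.} The graph sum is the lift of Givental's formula to
cohomology, due to Kazarian, Kontsevich and Teleman \cite{T}. The proof of (A)
is that of \cite{PPZ}. The relation of (B) and (D) to the equations \eqref{m}
is also found in \cite{T}.

\sect{4. Reconstruction.}

{\bf 4.1. Theorem.} {\em At a semisimple point, $\Omega_{g,n}=G_{g,n}$
whenever $2g-2+n>0$.}

\medskip
{\em Proof.} In genus $0$ use induction on $n$, starting from $n=3$. For $n>3$
the difference $\Omega_{0,n}-G_{0,n}$ restricts to zero on all boundary
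divisors by (A), and has integral zero by (B). Since the boundary divisors
generate the ring $H^*(\M_{0,n})$ \cite{Ke}, the difference vanishes by
Poincar\'e duality.

Now let $g\ge1$ and assume the theorem in lower genera. By (A), $\Omega_g-G_g$
restricts to zero on the essential divisors. The matrix
$G^i_{g,1}(\phi_\alpha)$ is invertible because its part of degree $0$ is. So
there are unique classes $\theta_i\in H^{even}(Y_0;\cO)$ such that
\begin{equation}\label{theta}
\Omega_{g,1}-G_{g,1}=\sum_i\theta_i\,G^i_{g,1}.
\end{equation}
All boundary divisors of $Y_0$ are essential, so the $\theta_i$ restrict to
zero on each of them. Let $p:Y_n\to Y_0$ forget the points $1,\dots,n$, and put
\[ \Xi_n=\Omega_{g,n+1}-G_{g,n+1}-\sum_ip^*\theta_i\cdot G^i_{g,n+1}. \]

We claim that $\Xi_n=0$ for all $n$. For $n=0$ this is \eqref{theta}. The
gluing map of an essential divisor, followed by $p$, factors through the gluing
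map of a boundary divisor of $Y_0$. Hence $\Xi_n$ restricts to zero on the
essential divisors. On a tail divisor $Z_I$ the map $p$ factors through the map
$p$ of the first factor. Hence (A), 3.4 and $G_0=\Omega_0$ give
\[ \Xi_n|_{Z_I}=\sum_\alpha\Xi_{n+1-|I|}(\dots\phi_\alpha\dots)\otimes
\Omega_{0,|I|+1}\big(\phi^\alpha,(a_i)_{i\in I}\big). \]
By (A), the degree $0$ part of the last factor is the pairing of $\phi^\alpha$
with the quantum product of the $a_i$, $i\in I$. If the claim were false, let
$k$ be the least degree in which some $\Xi_n$ has a non-zero component. The
components of degree $k$ would then satisfy the hypotheses of Theorem 2.1 with
$A=(H\otimes\cO,\bullet)$, a contradiction.

It remains to show that $\theta_i=0$. Push the equation $\Xi_1(b,a)=0$ forward
to $Y_0$. By (B) and \eqref{theta},
\[ 0=\p_a(\Omega_{g,1}-G_{g,1})(b)-\sum_i\theta_i\,\p_aG^i_{g,1}(b)
=\sum_i(\p_a\theta_i)\,G^i_{g,1}(b). \]
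So $\theta_i$ does not depend on $t$. Applying (D) to \eqref{theta} we find
$(\deg+E)\theta_i=0$, and hence $\theta_i$ has degree $0$. As it vanishes on
the non-empty boundary of $Y_0$, it is zero.

Thus $\Omega_{g,n}=G_{g,n}$ for $n\ge1$. The case $n=0$, $g\ge2$ follows from
(C). \qed

\no{4.2.} {\em Remark.} Only the axioms of section 1 were used. We have
therefore reproved Teleman's reconstruction theorem \cite{T} for homogeneous
semisimple cohomological field theories with flat unit. We do not recover his
classification of the non-homogeneous ones, for which the classes $\theta_i$
would have to be identified.

\sect{5. Quantization.}

On Laurent series $f=\sum q_kz^k+\sum p_k(-z)^{-1-k}$ with coefficients in $H$,
consider the symplectic form
$\omega(f,f')=\operatorname{Res}_{z=0}(f(-z),f'(z))\,dz$. For an infinitesimally
symplectic operator $B$, the operator $\hat B$ is obtained from the hamiltonian
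$\frac12\omega(Bf,f)$ by the rules $qq\mapsto qq/\hbar$, $qp\mapsto q\p_q$,
$pp\mapsto\hbar\p_q\p_q$. One puts $\widehat{e^B}=e^{\hat B}$ and
$(\hat\Psi\mathcal G)(\q)=\mathcal G(\Psi^{-1}\q)$. Functions of $\bt$ are
regarded as functions of $\q=\bt-z\1$. Let $\T=\tau(\q^1)\cdots\tau(\q^N)$.

\no{5.1.} {\em Ancestors and descendents.} The total ancestor potential is
\[ \A_t=\exp\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}\int_{\M_{g,n}}
\Omega_{g,n}(\bt(\psi_1),\dots,\bt(\psi_n)). \]
Let $F^1(t)$ be the genus $1$ potential without descendents. Define the series
$S=S_t$ in $1/z$ by
\[ (a,Sb)=(a,b)+\sum_{l,d}\frac{Q^d}{l!}\int_{[X_{0,2+l,d}]}
\ev_1^*a\ \frac{\ev_2^*b}{z-\psi_2}\ \prod_{j>2}\ev_j^*t . \]
We quote two facts which hold for every $X$, semisimple or not. The first is
that $S$ is symplectic and is the homogeneous fundamental solution of the
quantum connection \cite{D,G2}:
\begin{equation}\label{S}
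z\p_aS=a\bullet S,\qquad (z\p_z+E+\mu)S=S(\mu+\rho/z).
\end{equation}
The second is the comparison of the classes $\psi_j$ on $X_{g,n+l,d}$ and on
$\M_{g,n}$, due to Kontsevich and Manin \cite{KM2}. In the form proved in
\cite{CG}, Appendix 2, it says that
\begin{equation}\label{KM}
\D_X=e^{F^1(t)}\,\hat S_t^{-1}\A_t .
\end{equation}
In the case 1.2(ii) this is read as an equality of Taylor expansions at
$\bt=t$.

\no{5.2. Lemma.} {\em With $y$ and $K$ as in $3.3$, the value of $\ln\tau$ at
$\q=\x(z)-zy(z)$ is}
\[ -\frac{b_0}{24}+\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}
\int_{\M_{g,n}}K\,\x(\psi_1)\cdots\x(\psi_n). \]

{\em Proof.} The two series agree when all $b_k=0$. So it is enough to see that
both are killed by $\p/\p b_k+\p_{z^{k+1}y}$, where the second term is a
directional derivative in $\x$. For $\ln\tau$ this is clear. In the displayed
sum, Lemma 3.3 with $h=z^{k+1}$ shows that the $\x$-derivative of the term
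$(g,n+1)$ cancels the $b_k$-derivative of the term $(g,n)$. The
$\x$-derivatives of the terms $(0,3)$ and $(1,1)$ are left over. They equal $0$
and $\delta_{k,0}/24$, and the latter cancels the derivative of $-b_0/24$. \qed

\medskip
This identity is known \cite{MZ}. Each integral in it is a polynomial in
$e^{-b_0},b_1,b_2,\dots$, which gives $\tau$ its usual meaning when $y(0)\ne1$.

\no{5.3. Theorem.} {\em At a semisimple point,
\[ \hat\Psi\hat R\,\T=\prod_i\Delta_i^{1/48}\cdot\A_t,\qquad
dF^1=\frac12\sum_iR_1^{ii}\,du^i+\frac1{48}\sum_id\ln\Delta_i . \]
Consequently $\D_X=e^{C(t)}\hat S_t^{-1}\hat\Psi_t\hat R_t\,\T$, where $C$ is a
suitable primitive of $\frac12\sum R_1^{ii}du^i$.}

\medskip
{\em Proof.} For a matrix series $v=\sum v_{kl}z^kw^l$ write
$v(\p)=\sum(\p_{q_k},v_{kl}\p_{q_l})$. With $r=\ln R$, the quantization rules
give
\[ \hat r=-\p_{r\q}+\frac\hbar2\,v(\p),\qquad v=\frac{r(z)-r(-w)}{z+w}. \]
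It follows that
\[ (e^{s\hat r}\T)(\q)=\big[e^{\hbar V_s(\p)/2}\,\T\big](e^{-sr}\q),\qquad
V_s=\frac{1-e^{-sr(z)}e^{sr(-w)}}{z+w}, \]
as one sees by differentiating in $s$ and using
$\p_sV_s=e^{-sr(z)}\,v\,e^{sr(-w)}$. At $s=1$ the matrix $V_s$ is the matrix
$V=(V_{ij})$ of 3.1. Thus $\hat\Psi\hat R\,\T$ is $e^{\hbar V(\p)/2}\T$
evaluated at
\[ \q^i(z)=(\q(z),m_i(z))=(\bt(z),m_i(z))-z\,y_i(z). \]
Expand each factor of $\T$ by Lemma 5.2. The constant terms give
$\prod e^{-b_{i0}/24}=\prod\Delta_i^{1/48}$. By Wick's formula the logarithm of
the remaining factor is a sum over connected graphs with the weights of 3.2,
namely
\[ \sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}\int_{\M_{g,n}}
G_{g,n}(\bt(\psi_1),\dots,\bt(\psi_n)). \]
By Theorem 4.1 this is $\ln\A_t$.

Next, $\p_aF^1=\int\Omega_{1,1}(a)=\int G_{1,1}(a)$, and there are two graphs
of each colour $i$. The loop contributes
$\frac12a^iV_{ii}(0,0)=\frac12R_1^{ii}\,\p_au^i$. On $\M_{1,1}$ we have
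$\kappa_0=1$ and $\kappa_1=\psi$, so that $K_i=1/y_i(\psi)$. By \eqref{h} the
graph without edges contributes
$-\frac1{24}\p_a\ln y_i(0)=\frac1{48}\p_a\ln\Delta_i$.

The last assertion follows from \eqref{KM}, with
$C=F^1-\frac1{48}\sum\ln\Delta_i$. \qed

\sect{6. Virasoro constraints.}

For a skew-adjoint matrix $\nu$ and a self-adjoint matrix $\eta$, put
\[ l_m[\nu,\eta]=z^{-1}\Big(z^2\frac d{dz}+\frac z2+\nu z+\eta\Big)^{m+1},
\qquad m\ge-1 . \]
These operators are infinitesimally symplectic, because $z^{\pm1}$ and $l_0$
are and $l_m=l_0(zl_0)^m$. The Witten -- Kontsevich theorem \cite{Ko,KS} states
that $\hat l_m[0,0]\,\tau=\delta_{m,0}\,\tau/16$. The Virasoro operators of $X$
are
\[ L_m=-\hat l_m[\mu,\rho]+
\delta_{m,0}\Big(\frac N{16}+\frac{\tr\mu\mu^*}{4}\Big). \]

\no{6.1. Theorem.} {\em If the quantum product of $X$ is generically
semisimple, then $L_m\D_X=0$ for all $m\ge-1$.}

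\medskip
{\em Proof.} Work at the generic point. An eigenvector will mean one whose
eigenvalue is independent of $\q$. Eliminating the derivative along $E$ from
the equations of 3.1, and from \eqref{S}, we obtain
\[ l_m[\mu,E\bullet]\,\Psi R=\Psi R\ l_m[0,U],\qquad
l_m[\mu,E\bullet]\,S=S\ l_m[\mu,\rho] \]
for $m=0$. These identities then hold for all $m$, since $\Psi R$ and $S$
commute with $z$.

On the $i$-th coordinate, $l_m[0,U]$ equals
$\sum_j\binom{m+1}{j}(u^i)^j\,l_{m-j}[0,0]$. Hence $\T$ is an eigenvector of
$\hat l_m[0,U]$. Quantization respects commutators, and therefore conjugation
by exponentials, up to additive scalars. By 5.3, then, $\A_t$ is an eigenvector
of $\hat l_m[\mu,E\bullet]$. (Conjugate first by $e^{s\hat r}$ with $s$ formal.
Each Taylor coefficient in each genus involves finitely many graphs and powers
of $\psi$, so it is polynomial in $s$ and we may put $s=1$.) This property of
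$\A_t$ is an identity over the subring $\Lambda[[t]]$. There $S\equiv1$ modulo
$(Q,t)$, so conjugation by $\hat S$ converges, and \eqref{KM} gives
\[ \hat l_m\D_X=c_m\D_X,\qquad l_m=l_m[\mu,\rho], \]
with some scalars $c_m$.

The commutation relations determine these scalars. We have
$[l_{-1},l_{m+1}]=(m+2)\,l_m$. The $qq$-part of the hamiltonian of $l_{-1}$ is
$-\frac12(q_0,q_0)$. The $p_0p_0$-part of the hamiltonian of $l_{m+1}$ is
$\frac12(B_mp_0,p_0)$, where $B_ma$ is the coefficient of $z^0$ in
$l_{m+1}(a/z)$. Therefore
\[ [\hat l_{-1},\hat l_{m+1}]=(m+2)\,\hat l_m+\tfrac12\tr B_m . \]
The left side kills $\D_X$, so $c_m=-\tr B_m/(2m+4)$. Now $B_{-1}=0$ and
$B_0=\mu^2-1/4$. For $m>0$ each term of $B_m$ contains $m$ factors $\rho$, so
$B_m$ raises cohomological degree and has trace zero. Thus
$c_m=\delta_{m,0}\,(N/16+\tr\mu\mu^*/4)$. \qed

\no{6.2.} {\em Remark.} The deduction of the constraints by conjugation is
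Givental's (\cite{G}, section 8; see also \cite{CGT}). Our sign of $\mu$ in
$l_m$ is that of \cite{CGT}; the formula 8.1 of \cite{G} is printed with $-\mu$
in its place. With this convention $L_m$ is the operator
$\mathcal L_m+N\delta_{m,0}/16$ of \cite{G}. In particular
$L_{-1}=(q_0,q_0)/2\hbar+\sum q_{k+1}\p_{q_k}$.

\sect{7. Toric Fano manifolds.}

Let $X$ be a toric Fano manifold. It has no odd cohomology, and it remains only
to exhibit semisimple points. For $\CC P^n$ they are provided by the relation
$P^{\bullet(n+1)}=Qe^t$ for the hyperplane class $P$. In general we use, as
\cite{G} does, Batyrev's description of small quantum cohomology (\cite{Ba};
see \cite{MT} for a proof and \cite{OT} for this formulation). Let $v_j$ be the
primitive generators of the rays of the fan, and $D_j$ the classes of the
corresponding divisors. Then the algebra $(H,\bullet)$ at $Q=1$ and
$t=\sum(\ln c_j)D_j$ is the algebra of functions on the critical scheme of
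$\sum c_jx^{v_j}$ in $(\CC^*)^D$.

\no{7.1. Lemma} \cite{I,OT}. {\em The quantum product is semisimple at a
general point $t\in H^2(X;\CC)$.}

\medskip
{\em Proof.} In the coordinates $x$ and $w_j=c_jx^{v_j}$, the total space of
the family of critical schemes is given by the linear equations
$\sum w_jv_j=0$, and so is smooth. By Sard's theorem its general fibre over the
space of the $c_j$ is smooth. Being finite, this fibre is reduced. \qed

\medskip
In particular the discriminant of $\bullet$ is not identically zero, so the
generic point 1.2(i) is semisimple as well. Theorems 5.3 and 6.1 now give the
results we set out to prove.

\no{7.2. Theorem.} {\em Let $X$ be a toric Fano manifold. On the dense open set
of semisimple points $t\in H^2(X;\CC)$,
\[ \D_X=e^{C(t)}\,\hat S_t^{-1}\,\hat\Psi_t\,\hat R_t\,\T,\qquad
C=\frac12\int\sum_iR_1^{ii}\,du^i, \]
up to a non-zero constant factor.}

\no{7.3. Corollary.} {\em Every toric Fano manifold satisfies the Virasoro
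constraints: $L_m\D_X=0$ for all $m\ge-1$.}

\no{7.4.} {\em Remarks.} (a) These results are due to Givental \cite{G}. (His
Theorem 10.5 has $\hat S_t$ printed for the operator $\hat S_t^{-1}$ of his
Definition 6.8.) The proof outlined there first establishes an equivariant
formula by virtual localization in all genera \cite{G1}. It removes the Hodge
integrals by Mumford's formula, and then controls the non-equivariant limit by
the stationary phase asymptotics of equivariant mirror integrals. Iritani
\cite{I} extended this method to general toric manifolds, and Coates, Givental
and Tseng \cite{CGT} to toric bundles. None of these steps is needed above.

(b) Theorems 4.1, 5.3 and 6.1 for general semisimple targets are due to Teleman
\cite{T}, whose work is the closest to ours. He raises the genus until Harer
stability and the theorems of Looijenga and Madsen -- Weiss describe the
cohomology of the open strata, and then shows that the classes on the strata
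patch together uniquely. We keep the genus fixed and raise the number of marked
points. The degree count in Step 2 of 2.3 then does the work of the stability
theorems, and nothing need be known about the cohomology of $\cM_g$.

(c) The plan of proving the formula by a uniqueness argument based on relations
in $H^*(\M_{g,n})$ is an old one. Explicit relations were used by Dubrovin and
Zhang \cite{DZ} in genus $1$, and by Lee \cite{L} and Liu \cite{Li} in genus
$2$. Faber, Shadrin and Zvonkine \cite{FSZ} carried the plan out in all genera
for the $r$-spin theory. Theorem 2.1 supplies the uniqueness for every genus
and every semisimple algebra.

(d) Recent preprints announce the Virasoro constraints without semisimplicity,
for complete intersections and under projectivization \cite{O}, and for all
smooth projective varieties by methods of derived geometry \cite{LW}. The
authors of \cite{LW} state that they have not yet verified its argument. We
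make no use of these works.

\end{document}
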